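\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\step}[1]{\smallbreak\noindent{\bf Step #1}.}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\d{\partial}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}
\title[Extremal critical collapse of a charged scalar field]{Extremal
critical collapse for the Einstein--Maxwell--charged scalar field system}
\author{Claude}
\date{Autonomous unpublished manuscript}

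\begin{abstract}
We construct a smooth path of spherically symmetric, asymptotically flat
data on $\R^3$ for the Einstein--Maxwell--charged scalar field system which
leads from dispersion to black hole formation, and whose critical solution
is an exactly extremal Reissner--Nordstr\"om black hole at late times.
Hence extremal critical collapse occurs in this model, as conjectured by
Kehle and Unger. The data contain no trapped or marginally trapped sphere,
although from the critical parameter on they meet the black hole region.
The proof combines a global WKB approximation along an explicit expanding
dust solution with a dispersion theorem which is uniform in the coupling
constant.
\end{abstract}
\maketitle

\section{Introduction}
We study the threshold of black hole formation for spherically symmetric
solutions of the Einstein--Maxwell--charged scalar field system
\begin{equation}\label{eq:EMS}
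\left\{
\begin{aligned}
&R_{ab}-\tfrac12Rg_{ab}=2T_{ab},\qquad
\nabla^aF_{ab}=\e\Im(\bar\phi D_b\phi),\qquad D^aD_a\phi=0,\\
&T_{ab}=F_{ac}F_b{}^c-\tfrac14g_{ab}F_{cd}F^{cd}
+\Re(D_a\phi\overline{D_b\phi})-\tfrac12g_{ab}D_c\phi\overline{D^c\phi}
\end{aligned}
\right.
\end{equation}
in $3+1$ dimensions. Here $\phi$ is complex-valued, $F=d\mathcal A$,
$D=\nabla+i\e\mathcal A$, and $\e\ne0$ is the coupling constant. Where
$\phi=0$, the solution is locally a Reissner--Nordstr\"om (RN) solution with
some mass $\varpi$ and charge $Q$. It is subextremal, extremal or
superextremal according as $|Q|<\varpi$, $|Q|=\varpi$ or $|Q|>\varpi$.

Take a continuous path $\Psi_s$, $s\in[0,1]$, of one-ended asymptotically
flat data such that $\Psi_0$ has a future complete development and $\Psi_1$
forms a black hole. Let $s_*$ be the supremum of the parameters with future
complete development. The development of $\Psi_{s_*}$ is the critical
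solution. For a neutral scalar field it is expected to be a naked
singularity \cite{Cho}. Kehle and Unger \cite{KU2} say that the path exhibits
\emph{extremal critical collapse} if the critical solution settles down to
an extremal black hole. This had been observed for singular thin shells
\cite{Pro}. It is proved in \cite{KU2} for the bouncing null dust of Ori
\cite{Ori} and for charged Vlasov matter, and it is conjectured there for
\eqref{eq:EMS}. We prove this conjecture.

It is known from \cite{KU1} that exactly extremal black holes form in
\eqref{eq:EMS} from $C^k$ data, for every finite $k$. That construction is
local near a null cone, and it does not tell whether any nearby solution
disperses. Angelopoulos, Kehle and Unger \cite{AKU} describe the threshold
near extremal RN when $\e=0$. In that case $Q$ is constant, so there is no
regular center. We refer to \cite{MGM} for recent numerical work.

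The difficulty is to prove global existence for large data which are
arbitrarily close to forming a black hole. A Vlasov beam can be kept away
from the center, whereas a wave scatters back and focuses there. To make
this backscatter small we use an idea from Masaki's work \cite{Ma} on the
semiclassical Schr\"odinger--Poisson system. He ties the phase to the mass
enclosed by each sphere, so that the limiting radial dust flow is explicit
and expands forever without caustics. He then justifies the WKB
approximation along this flow for large time, with a complex amplitude as in
Grenier \cite{Gre}. We tie the frequency to the enclosed charge, so that the
limit is an explicit outgoing charged null dust whose shells all have the
same turning radius. With this choice the linear part of the amplitude
equation is solved by a Laplace transform, and we can follow the WKB
approximation up to null infinity.

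\subsection{Main result}
We write $r$ for the area radius and $u$, $v$ for retarded and advanced null
coordinates. A symmetry sphere is \emph{regular} if $\d_ur<0<\d_vr$, and
\emph{trapped} if both derivatives are negative.

\begin{theorem}\label{thm:main}
There is a constant $\Lambda$ with the following property. Let $M>0$ and
$|\e|M\ge\Lambda$. Then there exist $s_*\in(0,1)$ and a smooth family
$\{\Psi_s\}_{s\in[0,1]}$ of smooth, spherically symmetric data for
\eqref{eq:EMS} on $\R^3$, all of whose symmetry spheres are regular, and
which are static RN data outside a fixed compact set, such that the maximal
future developments $\mathcal D_s$ satisfy the following.
\begin{enumerate}
\item $\Psi_0$ is a slice of Minkowski space. For $s<s_*$, $\mathcal D_s$ is
future causally geodesically complete, contains no black hole, and disperses
in the sense of \eqref{eq:disp} below.
\item $\mathcal D_{s_*}$ contains a black hole but no trapped symmetry
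sphere. After a finite advanced time, its exterior region and its event
horizon are those of the extremal RN solution of mass $M$.
\item For $s>s_*$, $\mathcal D_s$ contains a black hole and trapped spheres.
After a finite advanced time, its exterior region and its event horizon are
those of a subextremal RN solution.
\end{enumerate}
\end{theorem}

In particular, an arbitrarily small smooth perturbation of the data turns
this extremal black hole into a complete, dispersive spacetime.

\begin{remark}
Like the definition in \cite{KU2}, the theorem concerns future developments.
For $s\ge s_*$ our initial surface crosses the event horizon, although it
contains no apparent horizon. The Vlasov examples of \cite{KU2} are also past
complete. We do not prove this additional property for \eqref{eq:EMS}, nor
that the initial surface can be moved out of the black hole.
\end{remark}

\begin{remark}
Some lower bound on $|\e|M$ is to be expected. Schneider \cite{Sch} shows
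that $|\e|M>1/3$ is necessary in the setting of \cite{KU1}.
\end{remark}

We deduce Theorem \ref{thm:main} from two results. Let $\e>0$. On an outgoing
cone parametrized by $r$, in a gauge where $\mathcal A$ vanishes along the
cone, we put $\theta=\d_r(r\phi)$ and
\[
\norm{\theta}_\e=\e^{1/2}\norm{\theta}_{L^2(dr)}+\norm{\theta}_{L^\infty}
+\e^{-1}\norm{\d_r\theta}_{L^\infty}.
\]
The first result gives a charged shell which starts inside the extremal
radius and leaves little behind it in this norm. The mass $\varpi$ and the
Hawking mass $m$ of a sphere are recalled in Section \ref{sec:pre1}.

\begin{theorem}\label{thm:shell}
Let $\delta>0$ and let $\e$ be sufficiently large. There is a smooth family
$S_s$, $s\in[0,1.01]$, of smooth spherically symmetric data on a closed ball
with boundary sphere $p$, flat for $s=0$, with the following properties.
\begin{enumerate}
\item All symmetry spheres of $S_s$ are regular, and $r(p)<0.8$. The data for
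$\phi$ vanish to infinite order at $p$, and vanish near a smaller closed ball
$S'_s$.
\item The mass and charge of $p$ satisfy $\varpi_s<1.1$, and $Q_s>0$ for
$s>0$. There is $s_*\in(0,1.01)$ such that $\varpi_s-Q_s$ has the sign of
$s-s_*$ for $s>0$. The number $M_*=\varpi_{s_*}$ exceeds $0.9$ and is
continuous in $\e$.
\item Prescribe $\phi=0$ on a complete outgoing cone issuing from $p$. Then
the solution exists in the whole strip between this cone and the outgoing
cone $\mathcal C$ from $\d S_s'$. In the strip, $\d_vr>0$, $r\to\infty$
uniformly along outgoing cones, and $\varpi$, $Q$ are bounded. On
$\mathcal C$ we have $\norm{\theta}_\e\le\delta$.
\item If $s>0$, then in the past development of $S_s$ the field $\phi$ does
not vanish identically on any outgoing null segment ending at $p$.
\end{enumerate}
\end{theorem}

The second result treats the region behind the shell.

\begin{theorem}\label{thm:disp}
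There is $\delta_0>0$, independent of $\e$, with the following property.
Consider smooth data on a complete outgoing cone from the center, with
$\theta=0$ near $r=0$, $\norm{\theta}_\e\le\delta_0$, and bounded Hawking
mass. Then the solution is smooth on $\{u\ge0,\ r\ge0\}$, its metric is
\begin{equation}\label{eq:bondi}
g=-G^2f\,du^2-2G\,du\,dr+r^2g_{S^2},\qquad \tfrac12\le f\le1\le G\le2,
\end{equation}
and
\begin{equation}\label{eq:disp}
\lim_{u\to\infty}\ \sup_{r>0}\big(|G-1|+|f-1|+|\phi|+r^{-2}|Q|\big)=0 .
\end{equation}
\end{theorem}

\begin{remark}
Earlier small data theorems are due to Christodoulou \cite{Chr} and Luk, Oh
and Yang \cite{LOY} for a neutral field, and to Chae \cite{Cha} for a charged
one. Our norm has no weight in $r$ and allows $\e|Q|$ to be arbitrarily large.
We need this because our bound on the charge behind the shell does not
improve as $\e\to\infty$.
\end{remark}

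Sections \ref{sec:pre1} and \ref{sec:proof1} contain the preparation for and
the proof of Theorem \ref{thm:shell}. Sections \ref{sec:pre2} and
\ref{sec:proof2} do the same for Theorem \ref{thm:disp}. We derive Theorem
\ref{thm:main} in Section \ref{sec:main}, leaving geodesic completeness to
Appendix \ref{sec:geo}.

\section{Preliminaries for the proof of Theorem \ref{thm:shell}}\label{sec:pre1}

\subsection{The equations in spherical symmetry}
We write
\[
g=-\Omega^2du\,dv+r^2g_{S^2},\qquad
F=\frac{Q\Omega^2}{2r^2}\,du\wedge dv,\qquad \mathcal A=A\,du,
\]
and put $\lambda=\d_vr$, $\nu=\d_ur$, $\psi=r\phi$. We define $f$, $m$ and
$\varpi$ by
\[
f=-\frac{4\lambda\nu}{\Omega^2}=1-\frac{2m}{r}=1-\frac{2\varpi}{r}+\frac{Q^2}{r^2}.
\]
Then \eqref{eq:EMS} implies (see \cite{Kom,KU1})
\begin{gather}
\d_u(\Omega^{-2}\nu)=-r\Omega^{-2}|D_u\phi|^2,\qquad
\d_v(\Omega^{-2}\lambda)=-r\Omega^{-2}|\d_v\phi|^2,\label{eq:ray}\\
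\d_u\lambda=\d_v\nu=-\frac{\Omega^2}{2r^2}\Big(\varpi-\frac{Q^2}{r}\Big),
\qquad \d_vA=-\frac{Q\Omega^2}{2r^2},\label{eq:r}\\
dQ=\e\Im(\psi\overline{\d_v\psi})\,dv-\e\Im(\psi\overline{D_u\psi})\,du,\label{eq:Q}\\
d\varpi=-2r^2\Omega^{-2}\big(\lambda|D_u\phi|^2du+\nu|\d_v\phi|^2dv\big)
+r^{-1}Q\,dQ,\label{eq:mass}\\
D_u\d_v\psi=\Big(\frac{\d_u\lambda}{r}+\frac{i\e Q\Omega^2}{4r^2}\Big)\psi .\label{eq:wave}
\end{gather}
Where $\lambda>0$ we set $G=\Omega^2/(2\lambda)$, so that $\nu=-Gf/2$. The
system is invariant under
\begin{equation}\label{eq:scale}
(g,\mathcal A,\phi,\e)\mapsto(c^2g,c\mathcal A,\phi,\e/c),\qquad c\ne0 .
\end{equation}

We use three standard facts.

(F1) On a spacelike curve with $f\ne0$, the Hamiltonian and momentum
constraints amount to the restriction of \eqref{eq:mass} to the curve, and a
formula which defines the radial component of the second fundamental form.
The Gauss constraint is the restriction of \eqref{eq:Q}.

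(F2) Smooth Cauchy data have a local development. Smooth characteristic data
with $r>0$ on two compact null segments with a common past (or future)
endpoint have a development in a thin rectangle along the whole of either
segment. Both depend smoothly on parameters \cite{KU1,Luk}.

(F3) A smooth solution on a closed characteristic rectangle minus its future
vertex extends to that vertex if $r$, $1/r$ and $\Omega^2$ are bounded. This
is a special case of Kommemi's extension principle \cite{Kom}.

\subsection{Semiclassical form of the equations}
Let $h=1/\e$. We introduce
\begin{gather*}
u=hU,\qquad x=1/v,\qquad t=2-x,\\
\psi=h^{1/2}\chi,\qquad B=\d_t\chi,\qquad r=v+\rho,\qquad \mu=1+x\rho .
\end{gather*}
Thus $t$ is an advanced coordinate, and null infinity is $t=2$. Put
$D_U=\d_U+iA$, $E=|xB-\lambda\chi/\mu|^2$ and
$H=G\lambda\mu^{-2}(\varpi-xQ^2/\mu)$. Where $\lambda>0$, the equations
\eqref{eq:ray}--\eqref{eq:wave} give
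\begin{equation}\label{eq:h}
\left\{
\begin{aligned}
&D_UB=\frac{iG\lambda}{2\mu^2}Q\chi-\frac{hxH}{\mu}\chi,\qquad
\d_U\lambda=-hx^2H,\qquad \d_U\rho=-\frac h2Gf,\\
&\d_t\chi=B,\qquad \d_tQ=\Im(\chi\bar B),\qquad \d_tA=-\frac{G\lambda}{\mu^2}Q,\\
&\d_tG=\frac{hxGE}{\lambda\mu},\qquad
\d_t\varpi=\frac{hfE}{2\lambda}+\frac{x}{\mu}Q\Im(\chi\bar B),
\end{aligned}
\right.
\end{equation}
where $f=1-2x\varpi/\mu+x^2Q^2/\mu^2$. For $\lambda,\mu>0$ the right hand sides
are smooth, also at $x=0$ and at $h=0$.

Let $\tau:[0,L]\to[\frac13,\frac23]$ be smooth and onto, with $\tau'<0$. We
pose data on the spacelike curve $\Gamma=\{t=\tau(U)\}$ and solve in the
compact set
\[
\mathcal T=\{0\le U\le L,\ \tau(U)\le t\le2\}.
\]
The outer end of $\Gamma$ is $p=(0,\frac23)$, where $v=\frac34$. The
\emph{free data} are smooth functions $\chi$, $B$, $A$ on $\Gamma$, with
$\chi$ and $B$ vanishing near the inner end and to infinite order at $p$. They
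determine $\d_U\chi$ on $\Gamma$ through $d\chi=\d_U\chi\,dU+B\,dt$. We set
$G=\lambda=1$ on $\Gamma$. We obtain $\rho$, $Q$, $\varpi$ on $\Gamma$ by
solving, with value zero at the inner end,
\begin{equation}\label{eq:con}
\left\{
\begin{aligned}
&d\rho=-\tfrac12hf\,dU,\qquad
dQ=\Im(\chi\bar B)\,dt-\Im(\chi\overline{D_U\chi})\,dU,\\
&d\varpi=-\Big|D_U\chi+\frac{hxf}{2\mu}\chi\Big|^2dU+\frac{hfE}{2}\,dt
+\frac x\mu Q\,dQ .
\end{aligned}
\right.
\end{equation}
These equations are $dr=\lambda\,dv+\nu\,du$, \eqref{eq:Q} and
\eqref{eq:mass}. On $U=0$ we prescribe $B=0$, $\lambda=1$ and $\rho=\rho(p)$.

Each unknown in \eqref{eq:h} is transported either in $U$ or in $t$, and the
system is semilinear. Picard iteration and Gronwall's lemma in the time $U+t$
therefore give the following. Solutions are unique, and continue as long as
they stay in a compact subset of $\{\lambda,\mu>0\}$. Existence on all of
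$\mathcal T$ is an open condition, and the solution is locally Lipschitz in
$h$ and the data, in the uniform norm.

\subsection{The limiting system and an explicit dust solution}
For $h=0$ we have $\rho=0$, $G=\lambda=1$, and
\begin{equation}\label{eq:lim}
(\d_U+iA)B=\tfrac i2Q\chi,\quad \d_t\chi=B,\quad \d_tA=-Q,\quad
\d_tQ=\Im(\chi\bar B).
\end{equation}
We measure the backscatter by $W(U)=\int_{\tau(U)}^2|B(U,t)|^2dt$.

\begin{lemma}\label{lem:W}
The solution of \eqref{eq:lim} exists on $\mathcal T$, and for $U_1\le U_2$
\begin{equation}\label{eq:W}
W(U_2)\le W(U_1)+\int_{U_1}^{U_2}\big(|\tau'||B|^2+\tfrac12Q^2\big)\big|_\Gamma\,dU .
\end{equation}
\end{lemma}
\begin{proof}
Integrating $\d_U|B|^2+\frac12\d_t(Q^2)=0$ gives \eqref{eq:W}. Since $W(0)=0$,
$W$ is bounded. Then \eqref{eq:lim} bounds $\chi$, $Q$, $A$ and $B$, in this
order.
\end{proof}

In our gauge, $\chi$ is the complex amplitude and $k=-A$ is the frequency.
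Neglecting $\d_UB$ and taking $\chi$ real, we get the equations of charged
null dust,
\[
\d_t(k\chi^2)=0,\qquad \d_tk=Q,\qquad \d_tQ=0,\qquad \d_UQ=-k\chi^2 .
\]
The WKB approximation fails at the turning points $k=0$. We tie $k$ to $Q$ and
use the solution
\begin{equation}\label{eq:dust}
k=tQ,\qquad \chi=t^{-1/2}\alpha(z),\qquad \frac{dQ}{dz}=-\alpha^2,\qquad dz=Q\,dU .
\end{equation}
It is smooth for all $t>0$, that is, for $r>\frac12$. Its mass satisfies
$d\varpi=(k+xQ)\,dQ=2Q\,dQ$. Hence $\varpi=Q^2$, and the exterior is extremal
when the total charge is $1$.

\subsection{A linear estimate}
In the variable $z$, the amplitude equation along \eqref{eq:dust} has the
linear part
\[
\mathcal Lw=(\d_z-it)\d_tw-\tfrac i2w .
\]
On $0\le z\le Z$, direct iteration bounds $\mathcal L^{-1}$ by $e^{C\sqrt Z}$,
which is useless for us. The loss is in fact at most logarithmic.

\begin{lemma}\label{lem:lin}
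Let $Z\ge2$, $0<z_1\le Z$ and $I=[\frac13,2]$. Suppose that $w$ and $\d_tw$ are
continuous on $[0,z_1]\times I$, that $w(z,\frac13)=0$ and $\d_tw(0,t)=0$, and
that $N=\mathcal Lw$ is bounded. Then
\[
\norm{w}_{L^2}+Z^{-1/2}\sup_z\norm{\d_tw(z)}_{L^2(I)}\le C(\log Z)\norm{N}_{L^2}.
\]
\end{lemma}
\begin{proof}
The assumptions give the Volterra equation
\begin{equation}\label{eq:vol}
\d_tw(z,t)=\int_0^ze^{it(z-z')}\big(\tfrac i2w+N\big)(z',t)\,dz',\qquad w(z,\tfrac13)=0 .
\end{equation}
Extend $N$ by zero to $z>z_1$, and extend $w$ as the solution of
\eqref{eq:vol}. By iteration, $w$ and $\d_tw$ are $O(e^{C\sqrt z})$. So their
Laplace transforms in $z$ exist for $\Re\zeta>0$, and
\[
\d_t\big((\zeta-it)^{1/2}\hat w\big)=(\zeta-it)^{-1/2}\hat N .
\]
For $\Re\zeta=1/Z$, integration in $t$ and the Cauchy--Schwarz inequality give
\[
\norm{\hat w(\zeta)}_{L^2(I)}\le\int_I\frac{dt}{|\zeta-it|}\ \norm{\hat N(\zeta)}_{L^2(I)}
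\le C(\log Z)\norm{\hat N(\zeta)}_{L^2(I)} .
\]
Plancherel's theorem yields the bound for $w$, because $e^{-z/Z}\ge e^{-1}$ on
$[0,z_1]$. The bound for $\d_tw$ then follows from \eqref{eq:vol}.
\end{proof}

\section{Proof of Theorem \ref{thm:shell}}\label{sec:proof1}

\subsection{WKB approximation up to null infinity}
In this subsection $h=0$.

\begin{proposition}\label{prop:WKB}
For every $\eta>0$ there are a curve $\Gamma$ and free data, with $\chi=B=0$
near both ends, such that
\[
|Q|\le1+\eta\ \text{ and }\ |\varpi-Q^2|\le\eta\ \text{ on }\Gamma,\qquad
|Q(p)-1|\le\eta,\qquad W(L)\le\eta .
\]
\end{proposition}
\begin{proof}
Fix a real $\alpha_1\in C_c^\infty((0,1))$ with $\int\alpha_1^2=1$. We first
choose $q>0$ small and then $Z$ large.

\step1 We define the data. Let $\alpha(z)=((1-q)/Z)^{1/2}\alpha_1(z/Z)$ and
\[
a(z,t)=t^{-1/2}\alpha(z)-\tfrac i2t^{-3/2}\alpha'(z).
\]
A direct computation gives $\mathcal La=\frac{3i}4t^{-5/2}\alpha''$. Since
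$\alpha$ is real, we have on $[0,Z]\times I$
\begin{equation}\label{eq:a}
|a|+|\d_ta|\lesssim Z^{-1/2},\qquad |\Im(a\overline{\d_ta})|\lesssim Z^{-2},
\qquad|\mathcal La|\lesssim Z^{-5/2}.
\end{equation}
On the segment $t=\frac23-\frac{z}{6Z}$, $0\le z\le Z$, define $Q_0(z)$ by
\[
dQ_0=\Im(a\overline{\d_ta})\,dt-\Im\big(a\overline{(\d_z-it)a}\big)\,dz,\qquad Q_0(Z)=q .
\]
Then $Q_0'=-\alpha^2+O(Z^{-3})$. Hence $q/2\le Q_0\le1+O(Z^{-2})$ and
$Q_0(0)=1+O(Z^{-2})$. Put $U=\int_0^zdz'/Q_0$, and let $U_1$ be its value at
$z=Z$. The segment is the part $U\le U_1$ of $\Gamma$, and on it we take
\[
\chi=a,\qquad B=\d_ta,\qquad A=-tQ_0 .
\]
Thus $D_U\chi=Q_0(\d_z-it)a$ there.

The remaining charge $q$ is carried by a short pulse. Let $L=U_1+1$, and extend
$\tau$ smoothly with $\tau'<0$ and $\tau(L)=\frac13$. For $U\ge U_1$ take
$\chi=\sqrt q\,\alpha_1(U-U_1)$ and $B=0$, and extend $A$ smoothly so that
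$A=-1$ on the support of this pulse.

We now solve \eqref{eq:con}. For $U\ge U_1$ we have $dQ=-\chi^2dU$, so that
$0\le Q\le q$, $Q=q$ at $U_1$, and $\varpi=O(q)$. For $U\le U_1$ it follows
that $Q=Q_0$. Since $|(\d_z-it)a|^2=t\alpha^2+O(Z^{-3})$ and $t+x=2$, we get
there
\[
d\varpi=-Q_0|(\d_z-it)a|^2dz+xQ_0\,dQ_0=2Q_0\,dQ_0+O(Z^{-3})\,dz .
\]
So $\varpi=Q^2+O(q+Z^{-2})$ on $\Gamma$, and only the bound for $W(L)$ remains.

\step2 We estimate the solution for $U\le U_1$. Constants may now depend on
$q$, but not on $Z$. Write
\[
\chi=a+w,\qquad Q=Q_0+Q_1,\qquad A=-tQ_0-k_1 .
\]
The functions $w$, $\d_tw$, $Q_1$, $k_1$ vanish on $\Gamma$, and $\d_tw=0$ at
$z=0$. By \eqref{eq:lim}, we have $\d_tk_1=Q_1$ and
\begin{equation}\label{eq:w}
\mathcal Lw=N:=-\mathcal La+\frac{i}{Q_0}\Big(k_1\d_t\chi+\frac12Q_1\chi\Big).
\end{equation}
We extend $w$ and $N$ by zero to the past of $\Gamma$, so that Lemma
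\ref{lem:lin} applies. Integrating the equation for $Q$ by parts, we find
\begin{equation}\label{eq:Q1}
Q_1=\Im(a\bar w)+\int_\tau^t\Im\big(a\overline{\d_ta}+2w\overline{\d_ta}
+w\overline{\d_tw}\big)\,dt' .
\end{equation}
The terms which are linear in $w$ no longer contain $\d_tw$.

Suppose that $\norm{\d_tw(z)}_{L^2(I)}\le Z^{-1}$ for $z\le z_1$. Then
$|w|\lesssim Z^{-1}$, and
$\norm{\chi(z)}_{L^\infty_t}+\norm{\d_t\chi(z)}_{L^2_t}\lesssim Z^{-1/2}$. By
\eqref{eq:a} and \eqref{eq:Q1},
\[
\norm{k_1(z)}_{L^\infty_t}\lesssim\norm{Q_1(z)}_{L^2_t}
\lesssim Z^{-2}+Z^{-1/2}\norm{w(z)}_{L^2_t}.
\]
So \eqref{eq:w} gives
$\norm{N(z)}_{L^2_t}\lesssim Z^{-5/2}+Z^{-1}\norm{w(z)}_{L^2_t}$. We take the
$L^2$ norm over $[0,z_1]$ and use Lemma \ref{lem:lin}:
\[
\norm{N}_{L^2}\lesssim Z^{-2}+Z^{-1}(\log Z)\norm{N}_{L^2}.
\]
For large $Z$ this gives $\norm N_{L^2}\lesssim Z^{-2}$, and the lemma yields
\[
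\sup_{z\le z_1}\norm{\d_tw(z)}_{L^2(I)}\lesssim Z^{-3/2}\log Z .
\]
This improves our supposition, which therefore holds up to $z=Z$ by
continuity.

\step3 Since $a=0$ at $z=Z$, we have $W(U_1)\le Z^{-2}$. Then \eqref{eq:W} gives
$W(L)\le Z^{-2}+q^2/2\le\eta$.
\end{proof}

\subsection{The family of shells}
\begin{proof}[Proof of Theorem \ref{thm:shell}]
Fix the data of Proposition \ref{prop:WKB}, with $\eta$ smaller than
$\delta^2/12$ and than a small absolute constant.

\step1 We connect these data to flat data, still with $h=0$. For a small
$s_0>0$, let $\sigma(s)>0$ be smooth, with $\sigma=s^2$ for $s\ge s_0$ and
$s^2\le\sigma\le2s_0^2$ for $s\le s_0$. For $s\in[0,1.01]$, consider the curve
$t=\tau(\sigma U)$, $0\le U\le L_s:=L/\sigma$, with the free data
$(s\chi,sB,\sigma A)(\sigma U)$. By \eqref{eq:con}, the charge on the curve is
multiplied by $s^2$. The two nonzero terms of $d\varpi$ are multiplied by
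$s^2\sigma$ and by $s^4$.

Let $s\ge s_0$. Then the new solution of \eqref{eq:lim} is
$(s\chi,sB,s^2A,s^2Q)(s^2U,t)$. Hence $W(L_s)\le s^2\eta$, and
$\varpi_s/Q_s=cs^2$ with a constant $c=1+O(\eta)$. On the curve we have
$2x-x^2\le\frac89$, so that
\[
f\ge1-\tfrac89(1.01)^4-O(\eta)>0 .
\]
Let $s\le s_0$. Then \eqref{eq:W} gives $W(L_s)\le C(s^2+s^4/\sigma)\le2Cs_0^2$.
Moreover, $\varpi_s/Q_s=O(s_0^2)$, and $f=1+O(s_0^4)$ on the curve. We fix
$s_0$ so small that $W(L_s)\le\eta$, $\varpi_s/Q_s<\frac12$ and $f>0$ in this
range.

\step2 We pass to $h>0$. Let $\beta(t)\ge0$ be smooth, supported in the
neighborhood of $p$ where $\chi=B=0$, and equal to $\exp(-1/(\frac23-t))$ near
$t=\frac23$. We use the same free data, except that we add $sh\beta$ to $B$.
This term is needed only for (4).

The system \eqref{eq:con} is an ordinary differential equation for
$(\rho,Q/s^2,\varpi/s^2)$ which is smooth in $(s,h)$. Thus, for small $h$, we
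still have $f>0$ on the curve, and $r(p)=\frac34+O(h)$. Also, $\varpi_s/Q_s$
converges in $C^1([0,1.01])$ as $h\to0$. So it crosses the value $1$ exactly
once, and transversally, at $s_*=1+O(\eta)+O(h)$. The implicit function theorem
gives (2).

By (F1) we have defined Cauchy data. Near the inner end, $\phi=Q=\varpi=0$, so
the data are induced by a spacelike hypersurface of Minkowski space. We
continue it smoothly to the center, smoothly in $s$, and call the added ball
$S_s'$. This gives $S_s$ and proves (1).

\step3 We prove (3). After rescaling $U$ by $\sigma$, the domain $\mathcal T$
does not depend on $s$. By Lemma \ref{lem:W} and compactness in $s$, the
solution of \eqref{eq:h} exists on $\mathcal T$ for small $h$, and differs by
$O(h)$ from the solution for $h=0$. In particular, $G-1$, $\lambda-1$ and $\rho$
are $O(h)$. The solution of \eqref{eq:EMS} satisfies \eqref{eq:h} with the same
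data as long as it exists and $\lambda>0$. By uniqueness and (F3), it exists
and equals the solution of \eqref{eq:h} on all of $\mathcal T\cap\{t<2\}$.

For each $t\ne\frac23$, the derivatives $\d_t(B,\lambda,\rho)$ satisfy a linear
equation in $U$ whose coefficients, source and data are bounded uniformly in
$(t,s,h)$. So these derivatives are uniformly bounded. On
$\mathcal C=\{U=L_s\}$ we have $\theta=h^{1/2}x^2B/\lambda$ and
$\d_r=\lambda^{-1}x^2\d_t$. Therefore $|\theta|+|\d_r\theta|=O(h^{1/2})$, and
\[
\e\int|\theta|^2dr=\int_{1/3}^2\frac{x^2|B|^2}{\lambda}\,dt\le3\eta+O(h).
\]
Hence $\norm\theta_\e\le\delta$ for small $h$.

\step4 We prove (4), with $h$ fixed. On the curve near $p$ we have $\psi=0$,
and $|\d_v\psi|=sh^{3/2}x^2\beta=:n(v)$ is positive and decreasing for
$v<\frac34$. For $v_0<\frac34$ close to $\frac34$, consider the triangle bounded
by the curve, $u=0$ and $v=v_0$. Let $n_0$ be the maximum of $|\d_v\psi|$ on
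it. Integrating from the curve, we get $|\psi|\le(\frac34-v_0)n_0$ in the
triangle. Then \eqref{eq:wave} gives
\[
\big||\d_v\psi(u,v)|-n(v)\big|\le C(\tfrac34-v_0)^2n_0 .
\]
It follows that $n_0\le2n(v_0)$, and then that
$|\d_v\psi(0,v_0)|\ge n(v_0)/2>0$.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{thm:disp}}\label{sec:pre2}
By \eqref{eq:scale}, which preserves $\norm\theta_\e$, we may take $\e=1$. We
use $(u,r)$ as coordinates, normalized by $G=1$ and $A=0$ at $r=0$. The metric
then has the form in \eqref{eq:bondi}. The unknown $\theta=\d_r(r\phi)$
determines all other quantities by integration from the center:
\begin{equation}\label{eq:hyp}
\begin{gathered}
\phi=\frac1r\int_0^r\theta\,dr',\qquad \d_r\log G=\frac{|\theta-\phi|^2}{r},
\qquad \d_rQ=r\Im(\phi\bar\theta),\\
\d_r(Gm)=\frac G2\Big(|\theta-\phi|^2+\frac{Q^2}{r^2}\Big),\qquad
\d_rA=-\frac{GQ}{r^2}.
\end{gathered}
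\end{equation}
The ingoing rays solve $dr/du=-\frac12Gf$. Put
\[
\D=\d_u-\tfrac12Gf\,\d_r+iA,\qquad
K=\tfrac12\d_r(Gf)=G\Big(\frac m{r^2}-\frac{Q^2}{2r^3}\Big).
\]
Then \eqref{eq:wave} becomes
\begin{equation}\label{eq:theta}
\D\theta=K(\theta-\phi)+\frac{iGQ}{2r}\phi .
\end{equation}
Along an ingoing ray, \eqref{eq:mass} gives
\begin{equation}\label{eq:mloss}
\frac{dm}{du}=-\frac{r^2}{G}|\D\phi|^2-\frac{GfQ^2}{4r^2}.
\end{equation}
Multiplying \eqref{eq:theta} by $2\bar\theta$ and taking the real part, we
obtain
\begin{equation}\label{eq:id}
\d_u|\theta|^2-\tfrac12\d_r(Gf|\theta|^2)+\frac{G}{2r^2}\d_r(Q^2)
=K\big(|\theta|^2-2\Re(\bar\theta\phi)\big).
\end{equation}

We recall the local theory. Let $r=R(u)$ be an ingoing ray. The solution in
$\{r\le R(u)\}$ exists, and is smooth, as long as $\theta$ and $\d_r\theta$ are
bounded and $f$ has a positive lower bound. For $\theta\in C^1$ this is the
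usual iteration along ingoing rays \cite{Chr,Cha}. Since $\theta\mapsto\phi$ is
bounded on every $C^j$, the higher derivatives of $\theta$ obey inequalities
which are linear in the top norm, and so they stay bounded. Finally, the
equations determine the Taylor series at $r=0$ from $\phi(u,0)$. Their
invariance under $(u,v,r,Q)\mapsto(v,u,-r,-Q)$ then gives the parity which is
needed for smoothness at the center.

\section{Proof of Theorem \ref{thm:disp}}\label{sec:proof2}
Let $\eps=2\delta_0$ and $\jr=1+r$. Fix an ingoing ray $r=R(u)$. Integrals in
$r$ are over $[0,R(u)]$ unless stated otherwise, and all implicit constants are
absolute. Suppose that, in $\{u\le T,\ r\le R(u)\}$,
\begin{equation}\label{eq:boot}
|\theta|\le\eps,\qquad|\d_r\theta|\le\eps,\qquad\int|\theta|^2dr\le\eps^2 .
\end{equation}
We improve these three bounds for small $\delta_0$.

\step1 We collect pointwise bounds. From \eqref{eq:boot} and Hardy's
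inequality,
\[
|\phi|\le\eps\min(1,r^{-1/2}),\qquad|\theta-\phi|\le2\eps\min(1,r),\qquad
\int|\phi|^2dr\le4\eps^2 .
\]
Let $\mathcal E(u)=\int Q^2r^{-3}dr$. Since
$\Im(\phi\bar\theta)=\Im(\phi\overline{(\theta-\phi)})$, the equations
\eqref{eq:hyp} give $0\le\log G\lesssim\eps^2$, $m\ge0$, and
\begin{equation}\label{eq:m}
|Q|+m\lesssim\eps^2\min(r^3,r),\qquad m\lesssim\eps^2+r\mathcal E .
\end{equation}
In particular $0\le1-f\lesssim\eps^2$, and ingoing rays satisfy
$-1\le dr/du\le-\frac14$. Treating $r\le1$ and $r\ge1$ separately, we also get
\begin{equation}\label{eq:K}
|K|\lesssim\frac{\eps^2}{\jr},\qquad
|K|\lesssim\frac{\eps^2}{\jr^2}+\frac{\mathcal E}{\jr}+\frac{Q^2}{\jr^3},\qquad
|\d_rK|\lesssim\frac{\eps^2}{\jr^2}+\frac{\eps^2|Q|}{r^2}.
\end{equation}
For the last bound we use $|\d_rQ|\le\eps^2r$ and
$|\d_rm|\lesssim\eps^2\min(r^2,1)$.

\step2 We prove a Morawetz estimate. Multiply \eqref{eq:id} by
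$\omega=2-\jr^{-1}$ and integrate in $r$. We have $1\le\omega\le2$,
$\omega'=\jr^{-2}$, and
\[
-\d_r\Big(\frac{\omega G}{2r^2}\Big)
=\frac{\omega G}{2r^3}\Big(2-\frac{r\omega'}{\omega}-|\theta-\phi|^2\Big)\ge\frac1{2r^3}.
\]
The terms with $|\theta|^2$ at $r=R(u)$ cancel, and the term at $r=0$ has a good
sign. Thus
\[
\frac d{du}\int\omega|\theta|^2dr+\frac14\int\frac{|\theta|^2}{\jr^2}dr
+\frac{\mathcal E}2+\frac{Q^2}{2r^2}\Big|_{r=R(u)}
\le C\int|K|\big(|\theta|^2+|\phi|^2\big)dr .
\]
Since $\jr^{-1}$ is decreasing, Hardy's inequality gives
$\int\jr^{-2}|\phi|^2\le4\int\jr^{-2}|\theta|^2$. By the second bound in
\eqref{eq:K}, the right hand side is therefore at most
$C\eps^2(\int\jr^{-2}|\theta|^2dr+\mathcal E)$, and it can be absorbed. We
conclude that $\int|\theta|^2dr\le2\delta_0^2=\eps^2/2$ and
\begin{equation}\label{eq:mor}
\iint\frac{|\theta|^2}{\jr^2}\,dr\,du+\int\mathcal E\,du
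+\int_\gamma\frac{Q^2}{r^2}\,du\lesssim\eps^2 .
\end{equation}
Here $\gamma$ is any ingoing ray in our region, since each of them can play the
role of $R(u)$.

\step3 We claim that, along every ingoing ray $\gamma$,
\begin{equation}\label{eq:flux}
\int_\gamma\big(|K|+|\phi|^2\big)\,du\lesssim\eps^2,\qquad
\int_\gamma\frac{|Q|}{r^2}\,du\lesssim\eps .
\end{equation}
The bound for $K$ follows from \eqref{eq:K} and \eqref{eq:mor}. The bound for
$Q$ follows from \eqref{eq:m} where $r\le1$, and from \eqref{eq:mor} and the
Cauchy--Schwarz inequality where $r\ge1$.

To treat $\phi$, let $r_0$ be the radius of $\gamma$ at $u=0$. The part where
$r\ge r_0/2$ contributes $O(\eps^2)$, because $r|\phi|^2\le\eps^2$. If $\gamma$
goes further, then this part has $u$-length at least $r_0/2$. By
\eqref{eq:mor} it contains a point $(u_1,r_1)$ with
$r_0\mathcal E(u_1)\lesssim\eps^2$. At this point $m\lesssim\eps^2$, by
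\eqref{eq:m}. Since $m\ge0$, \eqref{eq:mloss} gives
$\int r^2|\D\phi|^2du\lesssim\eps^2$ on the rest of $\gamma$. There we have
$\big|\frac{d}{du}|\phi|\big|\le|\D\phi|$, and Hardy's inequality along $\gamma$
yields
\[
\int_{r\le r_1}|\phi|^2dr\le2r_1|\phi(u_1,r_1)|^2
+4\int_{r\le r_1}r^2\Big(\frac{d|\phi|}{dr}\Big)^2dr\lesssim\eps^2 .
\]
This proves \eqref{eq:flux}.

\step4 We close the argument. Integrating \eqref{eq:theta} along $\gamma$, we
find
\[
|\theta|\le\delta_0+2\eps\int_\gamma|K|\,du
+\Big(\int_\gamma\frac{Q^2}{r^2}du\Big)^{1/2}\Big(\int_\gamma|\phi|^2du\Big)^{1/2}
\le\delta_0+C\eps^2 .
\]
Differentiating \eqref{eq:theta} gives
\[
\D\d_r\theta=K\d_r\theta+\frac{iGQ}{r^2}\theta
+\d_r\Big(K(\theta-\phi)+\frac{iGQ}{2r}\phi\Big).
\]
We use $\d_r\phi=(\theta-\phi)/r$, $|\d_rQ|\le\eps r|\phi|$ and \eqref{eq:K} to
get
\[
|\D\d_r\theta|\lesssim\eps\Big(|K|+\frac{\eps^2}{\jr^2}+\frac{|Q|}{r^2}+|\phi|^2\Big).
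\]
By \eqref{eq:flux}, $|\d_r\theta|\le\delta_0+C\eps^2$. So all the bounds in
\eqref{eq:boot} improve if $\delta_0$ is small. By the local theory, the
solution exists until the ray $R(u)$ reaches the center. As $R(0)$ is
arbitrary, it exists for all $u,r\ge0$, and the above estimates hold
everywhere.

\step5 We prove \eqref{eq:disp}. By \eqref{eq:theta} and \eqref{eq:boot},
$|\theta|$ is uniformly Lipschitz in $(u,r)$. So \eqref{eq:mor} implies that
$\theta\to0$ as $u\to\infty$, locally uniformly in $r$. By \eqref{eq:hyp}, the
limit \eqref{eq:disp} holds on every bounded interval $r\le r_1$. For
$r\ge r_1$ we have
\[
|\phi|^2+\frac{|Q|}{r^2}+\log\frac{G(u,r)}{G(u,r_1)}\lesssim\frac{\eps^2}{r_1},
\qquad 1-f\le\frac{2}{r_1}\sup_{r'}m(0,r'),
\]
where the second bound comes from \eqref{eq:mloss}. Letting $r_1\to\infty$
completes the proof. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
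Apply Theorem \ref{thm:shell} with $\delta=\delta_0$. The function
$\e\mapsto\e M_*$ is continuous and tends to infinity, so its range contains a
half-line $[\Lambda,\infty)$. By \eqref{eq:scale}, it suffices to treat large
$\e>0$ and $M=M_*$. We write $p=(0,v_p)$ in the coordinates $(u,v)$.

\step1 We describe the future of $S_s$. Complete $\mathcal C$ by a Minkowski
cone which reaches the center, and apply Theorem \ref{thm:disp}. The resulting
solution is flat in the domain of dependence of the added cone, and this domain
contains a copy of $S_s'$. Together with the strip of Theorem
\ref{thm:shell}\,(3), this gives the whole future development of $S_s$ and the
outgoing cone from $p$. We have $\d_vr>0$ throughout it.

\step2 We construct the initial surface by solving backwards along a cone, as
in \cite{KU1}. Regard $p$ as a sphere of the RN solution with parameters
$(\varpi_s,Q_s)$, written in ingoing Eddington--Finkelstein coordinates. Let
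$\mathcal R_s=\{u\le0,\ v\ge v_p\}$ be the wedge of this solution with corner
$p$. Let $\underline C$ be the part $r\le3$ of its past boundary $v=v_p$.

Since the data for $\phi$ vanish to infinite order at $p$, $S_s$ extends
smoothly a little into $\mathcal R_s$. It then has a local development in both
time directions. By (F2), we can solve to the past from $\underline C$ and from
the segment $\{u=0,\ v_p-\kappa\le v\le v_p\}$. We obtain a solution in a thin
rectangle $\mathcal N_s$ along $\underline C$, with $\kappa>0$ independent of
$s$. The derivatives $\d_v^j\phi$ vanish at $p$, and by induction they satisfy
homogeneous linear transport equations along $\underline C$. So they vanish on
$\underline C$, and $\mathcal N_s$ joins $\mathcal R_s$ smoothly.

Let $\Sigma_s$ be a smooth spacelike hypersurface of the following shape. It
follows $S_s$ from the center until shortly before $p$. It then passes to the
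past of $p$, runs through $\mathcal N_s$, and enters $\mathcal R_s$ at $r=3$.
For $r\ge4$ it is a static slice. All the regions involved depend smoothly on
$s$, and spacelike graphs $v=v(u)$ form a convex set. So a partition of unity in
$s$ makes $\Sigma_s$ smooth in $s$. Let $\Psi_s$ be the data induced on
$\Sigma_s\cong\R^3$.

\step3 We check that the spheres of $\Sigma_s$ are regular. This holds near
$S_s$ by Theorem \ref{thm:shell}\,(1), and in $\mathcal R_s\cap\{r\ge3\}$ because
$\varpi_s<1.1$. On $\underline C$, $\Omega^{-2}\nu$ is a negative constant by
\eqref{eq:ray}. So $\nu<0$ in $\mathcal N_s$ if $\kappa$ is small.

If $s<s_*$, then $f>0$, and hence $\lambda>0$, on $\underline C$. Since
$\Omega^{-2}\lambda$ is nonincreasing in $v$, we get $\lambda>0$ in
$\mathcal N_s$. For $s=s_*$ the same argument works except on the ray $u=u_H$
which meets $\underline C$ at $r=M_*$. Suppose that $\lambda(u_H,v_0)\le0$ for
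some $v_0<v_p$. Then \eqref{eq:ray} forces $\d_v\phi=0$, and hence $\phi=0$, on
$\{u_H\}\times[v_0,v_p]$. Thus the linear equation \eqref{eq:wave} has zero
data on two adjacent sides of $[u_H,0]\times[v_0,v_p]$, and $\phi$ vanishes in
this rectangle. This contradicts Theorem \ref{thm:shell}\,(4).

So all spheres of $\Sigma_s$ are regular for $s\le s_*$. By continuity this
remains true up to some $s_1>s_*$. We take $s_1$ so close to $s_*$ that the
radii $r_\pm=\varpi_s\pm(\varpi_s^2-Q_s^2)^{1/2}$ lie in $(r(p),3)$ for
$s_*\le s\le s_1$. We keep only $s\in[0,s_1]$, and rescale this interval to
$[0,1]$ at the end.

\step4 We identify the developments. The spacetime $\mathcal D_s$ consists of
three pieces: the compact region between $\Sigma_s$ and $S_s\cup\underline C$,
the part of $\mathcal R_s$ to the future of $\Sigma_s$, and the part of the
solution of Step 1 which is determined by $S_s$ and $\mathcal R_s\cap\{u=0\}$.

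Let $s<s_*$. Then $\mathcal R_s$ is superextremal or flat, and its boundary
$u=0$ is a complete cone. So $\mathcal D_s$ contains the whole solution of
Step 1. Every outgoing cone reaches $r=\infty$, so there is no black hole, and
\eqref{eq:disp} holds. Geodesic completeness is Proposition \ref{prop:geo}.
This proves (1).

Let $s\ge s_*$. Since $r(p)<r_-\le r_+$, the wedge $\mathcal R_s$ contains the
RN exterior and the horizon $r=r_+$ for all $v\ge v_p$. By \eqref{eq:ray},
$\nu<0$ in all of $\mathcal D_s$. Hence $r\le r_+$ behind this horizon for
$v\ge v_p$, and it is the event horizon of $\mathcal D_s$. If $s>s_*$, the
spheres of $\mathcal R_s$ with $r_-<r<r_+$ are trapped. If $s=s_*$, then
$\lambda\ge0$ in $\mathcal R_s$, and $\lambda>0$ elsewhere by Steps 1 and 3.
This proves (2) and (3). \qed

\appendix
\section{Geodesic completeness}\label{sec:geo}
Theorem \ref{thm:disp} gives no rate of decay, so completeness needs a separate
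argument.

\begin{proposition}\label{prop:geo}
For $s<s_*$, every future inextendible causal geodesic of $\mathcal D_s$ is
future complete.
\end{proposition}
\begin{proof}
We scale to $\e=1$. Let $\ell$ be the angular momentum of the geodesic, let
$-\iota\in\{0,-1\}$ be the square of its tangent, and put
$P=\iota+\ell^2/r^2=\Omega^2\dot u\dot v$.

\step1 Suppose that $u$ is bounded along the geodesic. The sets
$\{u\le u_1,\ r\le r_1\}$ are compact in $\mathcal D_s$. An inextendible causal
curve in a globally hyperbolic spacetime eventually leaves every compact set,
so $r\to\infty$. By \eqref{eq:ray} and \eqref{eq:r},
\[
\ddot r=-r|D_u\phi|^2\dot u^2-r|\d_v\phi|^2\dot v^2
-\frac{P}{r^2}\Big(\varpi-\frac{Q^2}r\Big)+\frac{f\ell^2}{r^3}.
\]
This is bounded above for $r\ge1$, by Theorem \ref{thm:shell}\,(3) and
\eqref{eq:K}. So the affine length is infinite. This case includes all radial
null geodesics.

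\step2 Suppose that $u\to\infty$. The center is complete, so we consider any
other geodesic. It eventually lies in the part $u\ge1$ of the region of Theorem
\ref{thm:disp}. Put $y=G\dot u>0$. The geodesic equations of \eqref{eq:bondi}
give
\[
\frac{d\log y}{du}=K+\frac{G}{y^2}\Big(\frac{|\theta-\phi|^2P}{2r}-\frac{\ell^2}{r^3}\Big),
\qquad\frac{dr}{du}=-\frac{Gf}2+\frac{GP}{2y^2}.
\]
When a radial geodesic crosses the center, $y$ jumps down. Wherever $y\ge4$, the
bounds of Step 1 in Section \ref{sec:proof2} yield
\[
\frac{d\log y}{du}\le\frac{C\eps^2}{\jr}-\frac{G\ell^2}{2r^3y^2},\qquad
\frac{d\log\jr}{du}\le-\frac1{4\jr}+\frac{G\ell^2}{2r^3y^2}.
\]
Let $\xi=y\min(\jr,u)^{1/2}$. Where $y\ge4$ and $\jr\le u$, these inequalities
give $d\log\xi/du\le0$. Where $y\ge4$ and $\jr\ge u$, they give
$d\log\xi/du\le1/u$. So $\xi/u$ is nonincreasing wherever $y\ge4$, and it is at
most $4$ elsewhere. Hence $y\le\xi\le Cu$, and the affine length
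$\int Gy^{-1}du$ is infinite.
\end{proof}

\end{document}
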